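\documentclass[a4paper, 12pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{{\sc Lemma}}[section]
\newtheorem{proposition}[lemma]{{\sc Proposition}}
\newtheorem{theorem}[lemma]{{\sc Theorem}}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{{\sc Remark}}
\numberwithin{equation}{section}

\def\Gb{{\mathfrak b}}\def\Gc{{\mathfrak c}}\def\Gg{{\mathfrak g}}
\def\Gh{{\mathfrak h}}\def\Gl{{\mathfrak l}}\def\Gp{{\mathfrak p}}
\def\Gt{{\mathfrak t}}\def\Gz{{\mathfrak z}}\def\GA{{\mathfrak A}}
\def\BC{{\mathbb C}}\def\BF{{\mathbb F}}\def\BK{{\mathbb K}}
\def\BP{{\mathbb P}}\def\BQ{{\mathbb Q}}\def\BR{{\mathbb R}}\def\BZ{{\mathbb Z}}
\def\CB{{\mathcal B}}\def\DD{{\mathcal D}}\def\CE{{\mathcal E}}
\def\CF{{\mathcal F}}\def\CG{{\mathcal G}}\def\CI{{\mathcal I}}
\def\CL{{\mathcal L}}\def\CM{{\mathcal M}}\def\CO{{\mathcal O}}
\def\CP{{\mathcal P}}\def\CQ{{\mathcal Q}}\def\CT{{\mathcal T}}
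\def\bq{{\mathbf q}}\def\tR{{\tilde R}}\def\hU{{\widehat U}}
\def\hW{{\widehat W}}\def\hO{{\widehat{\mathcal O}}}\def\ub{{\underline\beta}}
\DeclareMathOperator{\add}{add}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\slope}{slope}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title[Typical blocks of large quantum groups]
{Typical blocks of large quantum groups and the noncommutative Springer resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Large quantum groups include the De Concini-Kac forms of all contragredient quantum supergroups at roots of unity.
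We describe their typical blocks, for every Frobenius central character, in terms of the noncommutative Springer resolution of a reductive Lie algebra.
This gives a derived equivalence with coherent sheaves for the regular typical blocks, and formulas for dimensions, decomposition numbers and Cartan invariants in terms of Lusztig's canonical basis.
The proof rests on a uniqueness theorem, which characterizes the tilting bundle of Bezrukavnikov and Mirkovi\'c by its behavior under flops.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}
\subsection{}
Let $U_\zeta$ be the De Concini-Kac form of a quantized enveloping algebra at a root of unity $\zeta$.
An irreducible $U_\zeta$-module determines a conjugacy class in a semisimple group.
Lusztig \cite{L} predicted that the modules lying over a unipotent class are governed by a canonical basis in the $K$-group of the Springer fiber.
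For Lie algebras in large characteristic this is a theorem of Bezrukavnikov-Mirkovi\'c \cite{BM}, based on the derived localization of \cite{BMR}.
Its categorical form identifies a regular block with the noncommutative Springer resolution, which is the endomorphism algebra of a tilting bundle $\CE$ on the Grothendieck resolution.

In \cite{T1}, \cite{T2} Tanisaki approached the quantum case through $D$-modules on the quantized flag manifold (see also \cite{BK}), and reduced the derived equivalence to a conjecture on the cohomology of differential operators.
In \cite{T3}, \cite{T4} he carried out this program when the order of $\zeta$ is a suitable odd prime power, and obtained Lusztig's formula for regular blocks over unipotent classes.
Recent related work includes \cite{LTV}, \cite{Vu}.

The algebras $U_\zeta$ are, up to the choice of the Cartan part, one family among the large quantum groups of Andruskiewitsch-Angiono-Yakimov \cite{AAY}.
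The other families are the quantum supergroups of types $\mathfrak{sl}(m|n)$, $\mathfrak{osp}(m|2n)$, $D(2,1;a)$, $F(4)$, $G(3)$, and two families quantizing simple Lie algebras of characteristics 2 and 3.
It is shown in \cite{AAY} that their irreducible modules again lie over conjugacy classes, and the description of these modules is posed there as an open problem.
The $D$-module approach depends on the ordinary quantized flag manifold and does not apply as it stands.
Nor can we simply restrict to the even part, since a quantum supergroup has in general no natural subalgebra quantizing it.
In this paper we treat the typical blocks of all large quantum groups by a different method.

\subsection{}
Let $U$ be a large quantum group.
It is finite over a central subalgebra $Z$, and $K=\Spec Z$ has a map $\kappa$ to a semisimple group $G$.
For $z\in K$ let $U_z$ be the fiber of $U$.
We may assume that $\kappa(z)=g\exp x$ lies in a fixed Borel subgroup, with $g$ semisimple and $x$ a nilpotent element of the centralizer $\Gg^g$.
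Then $U_z$ has baby Verma modules $V_z(\lambda)$, all of the same dimension $d$.
We call $\lambda$ typical if it avoids the zeros of the Shapovalov determinant attached to the non-Cartan roots.
For a quantum supergroup these are the isotropic odd roots.

Let $W$ be the Weyl group of $\Gg^g$ and $\CB_x$ the Springer fiber of $x$ in $\Gg^g$.
We show that $W$ acts on the typical weights and that each orbit gives a block.
We then identify the completed block with an explicit algebra constructed from $\CE$ (Theorem \ref{thm:main}).
When the stabilizer $W_\lambda$ is trivial, this gives an equivalence
\begin{equation}
D^b(\Coh Y)\cong D^b(\Mod_f(\hU_\lambda))
\end{equation}
taking exotic sheaves to modules.
Here $\hU_\lambda$ is the block, completed along a transversal slice, and $Y$ is the correspondingly completed Grothendieck resolution.

Let $\CL_\sigma$ be the irreducible exotic sheaves on $\CB_x$, whose classes form Lusztig's canonical basis, and let $r_\sigma$ be the coefficient of $[\CL_\sigma]$ in the class of a point.
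If $W_\lambda$ is generated by reflections, the irreducible modules $L_\sigma$ of the block of $U_z$ and their projective covers $P_\sigma$ satisfy
\begin{gather}
\dim L_\sigma=d\cdot\chi(\CL_\sigma\otimes\CO(\nu_\lambda)),\\
[V_z(\lambda):L_\sigma]=r_\sigma,\qquad
[P_\sigma:L_\tau]=|W\lambda|\,r_\sigma r_\tau
\end{gather}
(Theorem \ref{thm:numerics}).
Here $\nu_\lambda$ is an explicit rational weight, and the Euler characteristic is extended to it as a polynomial.
There is no condition on the size or the prime factors of the order of the root of unity beyond the definition of $U$.

\subsection{}
The Grothendieck resolution is one of $|W|$ small resolutions of $\Gg\times_{\Gh/W}\Gh$, which are related by flops.
Our main tool is the following uniqueness statement (Theorem \ref{thm:unique}).
Suppose that a reflexive module has a Cohen-Macaulay endomorphism ring and is a vector bundle on all of these resolutions.
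Then, up to the extended affine Weyl group, it is a sum of summands of the dual of $\CE$.
We produce such a module from the baby Verma modules of $U$, using a discriminant computation in codimension one.
No ring of differential operators is needed.

Several ingredients have precedents.
The functors $\Theta_\alpha$ of Section 2 are the reflection functors of \cite{BM}, written in terms of Soergel bimodules.
Our degree conditions on rational curves resemble those of Van den Bergh \cite{V} and the windows of \cite{HS}.
The control of a block by baby Verma modules in codimension one goes back to Andersen-Jantzen-Soergel \cite{AJS}.
For complex Lie superalgebras, strongly typical blocks were related to the even part by Gorelik \cite{Go}.

For $U$ of Cartan type all weights are typical.
In the other types we do not determine the atypical blocks, which cannot have the form described above (see Remark \ref{rem:atypical}).

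\subsection{}
Section 1 collects the facts on large quantum groups which we use.
Section 2, which does not involve quantum groups, contains the uniqueness theorem.
In Section 3 we construct a split Azumaya algebra from a typical weight.
The main results are stated and proved in Section 4.

\section{Large quantum groups}
\subsection{The algebra $U$}
\subsubsection{}
Let $Q=\bigoplus_{i\in I}\BZ\alpha_i$ be a lattice, and let $\bq:Q\times Q\to\BC^\times$ be a bicharacter whose values are roots of 1 and whose Nichols algebra is finite-dimensional.
We denote by $\Delta^+$ its set of positive roots and by $\Delta_c^+$ the subset of Cartan roots (see \cite{An}).
Distinct positive roots are not proportional.
For $\beta\in\Delta^+$ let $N_\beta>1$ be the order of $q_\beta=\bq(\beta,\beta)$, and set
\[
d=\prod_{\beta\in\Delta^+}N_\beta .
\]
Following \cite{AAY} we assume
\begin{itemize}
\item[(a)] $\bq$ belongs to a one-parameter family, so that it is of Cartan type, of super type, or of type $\mathtt{wk}(4)$ or $\mathtt{br}(2)$,
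\item[(b)] $\bq(N_\beta\beta,\gamma)=\bq(\gamma,N_\beta\beta)=1$ for $\beta\in\Delta_c^+$, $\gamma\in Q$.
\end{itemize}
The large quantum group $U$ is the $Q$-graded algebra generated by the group algebra $U^0=\bigoplus_{\gamma,\gamma'\in Q}\BC k_\gamma l_{\gamma'}$ and elements $e_i$, $f_i$ of degrees $\alpha_i$, $-\alpha_i$.
The relations are
\begin{gather*}
k_\gamma uk_\gamma^{-1}=\bq(\gamma,\deg u)u,\qquad
l_\gamma ul_\gamma^{-1}=\bq(\deg u,\gamma)^{-1}u
\qquad(u=e_i,f_i),\\
e_if_j-f_je_i=\delta_{ij}(k_{\alpha_i}-l_{\alpha_i}),
\end{gather*}
together with the relations of the distinguished pre-Nichols algebra among the $e_i$ and among the $f_i$.
Let $U^+$, $U^-$ be the subalgebras generated by the $e_i$ and by the $f_i$ respectively.

\begin{proposition}[\cite{An}, \cite{AAY}]\label{prop:U}
\begin{itemize}
\item[\rm(i)]
We have $U\cong U^-\otimes U^0\otimes U^+$.
There are root vectors $e_\beta$, $f_\beta$ of degrees $\pm\beta$ $(\beta\in\Delta^+)$ whose ordered monomials, with exponent less than $N_\beta$ for $\beta\notin\Delta_c^+$, form bases of $U^\pm$.
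They may be chosen so that a prescribed $f_i$ is the last factor.
\item[\rm(ii)]
There is a sublattice $Q_0\subset Q$ of finite index, containing $N_\beta\beta$ for $\beta\in\Delta_c^+$, such that
\[
e_\beta^{N_\beta},\quad f_\beta^{N_\beta}\quad(\beta\in\Delta_c^+),\qquad
k_\gamma,\quad l_\gamma\quad(\gamma\in Q_0)
\]
generate a central subalgebra $Z$.
It does not depend on the choice of root vectors.
The quotient of $U$ by the $e_\beta^{N_\beta}$, $f_\beta^{N_\beta}$ is the double of the bosonized Nichols algebra.
\item[\rm(iii)]
For $\beta\in\Delta_c^+$ there are a large quantum group $U'$ and an algebra isomorphism $U'\to U$ which matches the central subalgebras in {\rm(ii)}.
It acts on degrees and on the indices of $k_\gamma$, $l_\gamma$ by an automorphism of $Q$ which matches the bicharacters and takes a simple Cartan root of $U'$ to $\beta$.
\end{itemize}
\end{proposition}

\subsubsection{}
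Set $Z^0=Z\cap U^0$ and $K=\Spec Z$.
We regard $K^0=\Spec Z^0$ as the subvariety of $K$ on which all $e_\beta^{N_\beta}$, $f_\beta^{N_\beta}$ vanish.
For $z\in K$ we denote by $U_z$ the fiber of $U$ at $z$.

The elements $\pm N_\beta\beta$ $(\beta\in\Delta_c^+)$ form a root system.
Let $G$ be the adjoint semisimple group with this root system, $T$ a maximal torus, and $\Gg$, $\Gt$ their Lie algebras.
We write $\ub$ for the root of $G$ corresponding to $N_\beta\beta$, and $B^-=TN^-$ for the Borel subgroup with roots $-\ub$.
Let $T$ act on $Z$ so that $Z^0$ is fixed and $e_\beta^{N_\beta}$, $f_\beta^{N_\beta}$ have weights $-\ub$, $\ub$.
This action comes from the grading.
In particular, each $a\in\Gt$ acts through a derivation of $U$ which multiplies a homogeneous element by a linear function of its degree.

\begin{proposition}[{\cite[Theorems B, C and 8.2]{AAY}}]\label{prop:K}
There are a smooth morphism $\kappa:K\to G$ and an action $a\mapsto\xi_a$ of $\Gg$ on $K$ by vector fields, extending that of $\Gt$, with the following properties.
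\begin{itemize}
\item[\rm(i)]
$\kappa$ is equivariant for the conjugation action on $G$, and each $\xi_a$ extends to a derivation of $U$.
\item[\rm(ii)]
The subvariety $\kappa^{-1}(B^-)$ is defined by the $e_\beta^{N_\beta}$.
It is $T$-equivariantly isomorphic to $K^0\times N^-$, with $\kappa(t,n)=\kappa(t)n$.
We have $\kappa(K^0)\subset T$, and $\ub\circ\kappa=(k_\beta l_\beta^{-1})^{\pm N_\beta}$ on $K^0$.
\item[\rm(iii)]
If $g\in B^-$ is conjugate to $\kappa(z)$, then $U_z\cong U_{z'}$ for some $z'\in\kappa^{-1}(g)$.
\end{itemize}
\end{proposition}

In the language of \cite{AAY}, $K$ is a product of two opposite Borel subgroups, $\kappa$ is the quotient of the two components, and $\xi$ is the dressing action.
The dressing vector fields are $Z$-linear combinations of Hamiltonian vector fields, and these extend to $U$ because $(U,Z)$ is a Poisson order.
Statement (iii) expresses the constancy of $U_z$ along symplectic leaves.
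The sign in (ii) will play no role.

\subsection{Slices}\label{ss:slice}
Fix $t\in K^0$ and set $g=\kappa(t)$.
The centralizer $\Gg^g$ has the root system
\[
\Phi=\{\pm\ub\mid\beta\in\Delta_t^+\},\qquad
\Delta_t^+=\{\beta\in\Delta_c^+\mid t(k_\beta^{N_\beta})=t(l_\beta^{N_\beta})\}.
\]
Let $W$ be its Weyl group and $\Lambda$ its weight lattice.
Let $\Gz$ be the kernel of $d\kappa$ at $t$, regarded as an abelian Lie algebra, and set
\[
\Gl=\Gg^g\oplus\Gz,\qquad
\Gb=(\Gg^g\cap\Lie B^-)\oplus\Gz,\qquad
\Gh=\Gt\oplus\Gz .
\]
We denote by $R$, $R_\Gb$, $S$ the completed local rings of $\Gl$, $\Gb$, $\Gh$ at $0$.

\begin{lemma}
The completed local ring of $\kappa^{-1}(G^g)$ at $t$ is $\Gg^g$-equivariantly isomorphic to $R$, in such a way that $\kappa(a,c)=g\exp a$ for $a\in\Gg^g$, $c\in\Gz$.
\end{lemma}
\begin{proof}
The space $\Gz$ is tangent to $K^0$, so it has weight zero.
For a root vector $a\in\Gg^g$ the vector $\xi_a(t)$ lies in $\Gz$ and has non-zero weight, and hence vanishes.
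Thus $\Gg^g$ preserves the maximal ideal of the local ring.
It acts semisimply modulo each power of this ideal, since $\Gt$ does, and it acts trivially on $\Gz$.
So the coordinates pulled back by $\kappa$ can be completed by invariant ones.
\end{proof}

We fix this identification and set
\[
\hU=U\otimes_ZR .
\]
By Proposition \ref{prop:K} the adjoint action of every $a\in\Gl$ on $R$ extends to a derivation $\partial_a$ of $\hU$.
The ring $S$ is the completion of $Z^0$ at $t$.
The $e_\beta^{N_\beta}$ vanish in $R_\Gb$, and by $T$-invariance $Z^0$ maps into the subring $S\subset R_\Gb$.

We say that $z\in K$ is standard if $z=(t,\exp x)$ with $x\in\Gg^g\cap\Lie N^-$, and $\Ad(\phi(c))x=c^2x$ for some cocharacter $\phi$ of $T$.
By the Jordan decomposition, the Jacobson-Morozov theorem and Proposition \ref{prop:K} (iii), every fiber of $U$ is isomorphic to the fiber at a standard point.

\subsection{Typical weights}
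Let $X$ be the finite set of characters of $U^0$ extending $t$.
Each $\lambda\in X$ lifts uniquely to a $Z^0$-algebra homomorphism $\tilde\lambda:U^0\to S$.
Inducing from $U^0U^+$ we obtain a $\hU\otimes_RR_\Gb$-module $V(\lambda)$, generated by a vector $v_\lambda$ of weight $\tilde\lambda$ killed by the $e_i$.
Let $e^J$, $f^J$ denote the $d$ ordered monomials in which the exponent of each $\beta$ is less than $N_\beta$.
Then the $f^Jv_\lambda$ form an $R_\Gb$-basis of $V(\lambda)$.
In the same way we have the $d$-dimensional baby Verma module $V_z(\lambda)$ over $U_z$ for $z=(t,n)$.
We write $\lambda-\gamma\in X$ for the weight of the vectors of degree $-\gamma$ in $V_t(\lambda)$.

Let $\Sh_\lambda(J,J')\in S$ be the coefficient of $v_\lambda$ in $e^Jf^{J'}v_\lambda\in V(\lambda)\otimes_{R_\Gb}S$.
It vanishes unless $e^J$ and $f^{J'}$ have opposite degrees.
We denote by $\Sh_\lambda\in S$ the determinant of this $d\times d$ matrix.
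At any point of $\Spec S$ the kernel of the matrix is the largest proper submodule of the specialization of $V(\lambda)$.
Define a character $\rho$ of $Q$ by $\rho(\alpha_i)=q_{\alpha_i}$.

\begin{proposition}[Heckenberger-Yamane \cite{HY}]\label{prop:HY}
Up to a unit, the determinant of the part of degree $\gamma$ of this matrix is
\[
\prod_{\beta\in\Delta^+}\prod_{m=1}^{N_\beta-1}
\bigl(\rho(\beta)\tilde\lambda(k_\beta)-q_\beta^m\tilde\lambda(l_\beta)\bigr)^{P(\gamma,\beta;m)},
\]
where $P(\gamma,\beta;m)$ is the number of $e^J$ of degree $\gamma$ in which the exponent of $\beta$ is at least $m$.
\end{proposition}

We say that $\lambda\in X$ is typical if
\[
\rho(\beta)\lambda(k_\beta)\ne q_\beta^m\lambda(l_\beta)
\qquad(\beta\in\Delta^+\setminus\Delta_c^+,\ 0<m<N_\beta).
\]

Let $\beta\in\Delta_c^+$.
We have $\rho(\beta)^{N_\beta}=1$.
Indeed, this is clear for a simple root, and a reflection of the Weyl groupoid multiplies $\rho(\beta)$ by a power of $\bq(\alpha_i,\beta)\bq(\beta,\alpha_i)$ (\cite[Section 2.3]{HY}).
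Hence the factors attached to $\beta$ are units unless $\beta\in\Delta_t^+$.
For $\beta\in\Delta_t^+$ we define $m_\beta(\lambda)$ by
\[
\rho(\beta)\lambda(k_\beta l_\beta^{-1})=q_\beta^{m_\beta(\lambda)},\qquad
1\leqq m_\beta(\lambda)\leqq N_\beta .
\]
The only possible non-unit factor attached to $\beta$ is the one with $m=m_\beta(\lambda)$, and it is a unit times the root $\ub\in S$.
Non-unit factors attached to two different positive roots have independent differentials.
Therefore
\begin{equation}\label{eq:ord}
\ord_\ub\Sh_\lambda=d\,(1-m_\beta(\lambda)/N_\beta)\qquad(\beta\in\Delta_t^+),
\end{equation}
and, writing $\delta\in S$ for the product of the positive roots of $\Phi$,
\begin{equation}\label{eq:typ}
\lambda\text{ is typical}\iff\Sh_\lambda\text{ is invertible in }S[\delta^{-1}].
\end{equation}
Finally, a Cartan root $\beta$ has order exactly $N_\beta$ in $Q/Q_0$, since $k_\beta^m$ is central only if $q_\beta^m=1$.
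Hence
\begin{equation}\label{eq:equi}
\lambda\mapsto\lambda(k_\beta l_\beta^{\pm1})\text{ takes $N_\beta$ values on $X$, each equally often.}
\end{equation}

\section{Vector bundles on the Grothendieck resolution}
\subsection{Admissible modules}
\subsubsection{}
In this section $\Gl\supset\Gb\supset\Gh$ may be any complex reductive Lie algebra with a Borel and a Cartan subalgebra.
We keep the notation $\Phi$, $W$, $\Lambda$, $R$, $S$, $\delta$.
The positive roots are those not occurring in $\Gb$.
The group $\hW=W\ltimes\Lambda$ acts on $\Lambda_\BR=\BR\otimes\Lambda$.
An alcove is a connected component of the complement of the hyperplanes $\langle\nu,\alpha^\vee\rangle=n$ $(\alpha\in\Phi$, $n\in\BZ)$.

Let $\CB$ be the flag manifold of $\Gl$, and set
\[
\tilde\Gl=\{(a,\Gb')\in\Gl\times\CB\mid a\in\Gb'\},\qquad
Y=\tilde\Gl\times_\Gl\Spec R,\qquad
\tR=R\otimes_{S^W}S .
\]
The scheme $Y$ is regular, and its closed points are those of the zero section $\CB$.
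Let $\CI$ be the ideal of $\CB$.
We recall some standard facts.
\begin{itemize}
\item[(G1)]
$\tR=\Gamma(Y,\CO_Y)$ is a normal local domain, and $H^i(\CB,\CI^n/\CI^{n+1})=0$ for $i>0$, $n\geqq0$.
The line bundles on $Y$ are the $\CO(\mu)$, $\mu\in\Lambda$, pulled back from $\CB$.
Each root defines a regular irreducible divisor in $Y$.
\item[(G2)]
$Y\to\Spec\tR$ is an isomorphism over the regular elements of $\Gl$, and hence in codimension one on both sides.
The morphism $Y\to\Spec R$ has trivial relative dualizing sheaf.
It is small: a fiber of dimension $f>0$ lies over a prime of height greater than $2f$.
\item[(G3)]
For a simple root $\alpha$ let $\varpi:Y\to Y_\alpha$ be the map to the corresponding partial Grothendieck resolution.
Before completion it is locally a smooth base change of $\widetilde{\mathfrak{sl}}_2\to\mathfrak{sl}_2$, and $\widetilde{\mathfrak{sl}}_2$ is the total space of $\CO_{\BP^1}(-1)^{\oplus2}$.
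The morphism $Y_\alpha\times_{\Gh/s_\alpha}\Gh\to\Spec\tR$ is an isomorphism where the roots other than $\pm\alpha$ are invertible.
\end{itemize}
Thus $\varpi$ is finite outside a subscheme $Y^\alpha\supset\CB$ of codimension two, which is a $\BP^1$-bundle over a connected regular scheme $C^\alpha$.
We call the fibers of $Y^\alpha\to C^\alpha$, over arbitrary points, the $\alpha$-lines.
By the degrees of a vector bundle on a line we mean the integers in its splitting type.
The degree of $\CO(\mu)$ on an $\alpha$-line is $\langle\mu,\alpha^\vee\rangle$.

The singular locus of $\Spec\tR$ has one generic point $\Gc_\alpha=\Gc_{-\alpha}$ over each prime $(\alpha)$ of $S$.
It has height three, and $w\Gc_\alpha=\Gc_{w\alpha}$.
For simple $\alpha$ the fiber of $Y$ over $\Gc_\alpha$ is the generic $\alpha$-line.

\subsubsection{}
All reflexive modules are assumed to be finitely generated.
By (G2), taking global sections is an equivalence from reflexive sheaves on $Y$ to reflexive $\tR$-modules.
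We denote its inverse by $M\mapsto M^\sharp$.
The group $\hW$ acts on isomorphism classes of reflexive modules: $W$ acts through its action on $\tR$, and $\mu\in\Lambda$ acts by tensoring $M^\sharp$ with $\CO(\mu)$.

We also write $\CO(\mu)$ for the module $\Gamma(Y,\CO(\mu))$.
Then $\hat w\CO(\mu)\cong\CO(\hat w\mu)$ for $\hat w\in\hW$.
Indeed, this is clear where $\delta\ne0$, and the complement is a union of principal prime divisors.
If $\det M^\sharp=\CO(\mu)$, we set
\[
\slope(M)=\mu/\rank M\in\Lambda_\BR ,
\]
so that $\slope(\hat wM)=\hat w\slope(M)$.
If $M^\sharp$ is locally free, we denote by $\ch(M)\in H^*(\CB,\BQ)$ the Chern character of $M^\sharp|_\CB$.
We let $\hW$ act on $H^*(\CB,\BQ)$ by the usual action of $W$ and multiplication by $e^\mu=\ch(\CO(\mu))$.
We write $\add M$ for the class of direct summands of finite sums of copies of $M$.

\begin{lemma}\label{lem:line}
Let $\alpha$ be simple, $\CF$ a vector bundle on $Y$, and $\ell$ the $\alpha$-line over $y\in C^\alpha$.
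\begin{itemize}
\item[\rm(i)]
We have $(R^1\varpi_*\CF)_y=0$ if and only if the degrees of $\CF$ on $\ell$ are at least $-1$.
In this case every section of $\CF|_\ell$ extends to a neighborhood of $\ell$.
\item[\rm(ii)]
If the degrees of $\CF$ on $\ell$ differ by at most one, then $\CF$ is a direct sum of line bundles $\CO(\mu)$ in a neighborhood of $\ell$.
\end{itemize}
\end{lemma}
\begin{proof}
The conormal bundle of $\ell$ in $\varpi^{-1}(\Spec\CO_{Y_\alpha,y})$ has non-negative degrees, and the fibers of $\varpi$ have dimension at most one.
So (i) follows from the theorem on formal functions.
For (ii) take a sum of line bundles $\CG$ with $\CG|_\ell\cong\CF|_\ell$, and apply (i) to $\CG^\vee\otimes\CF$.
\end{proof}

In particular, for any root $\alpha$ the localization $\CO(\mu)_{\Gc_\alpha}$ depends only on $n=\langle\mu,\alpha^\vee\rangle$.
We denote it by $\CO_\alpha(n)$.

We say that a reflexive module $M$ is admissible if $(wM)^\sharp$ is locally free for every $w\in W$.
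For $\nu\in\Lambda_\BR$ let $\CP(\nu)$ be the class of admissible $M$ such that, for every $\alpha\in\Phi$, the module $M_{\Gc_\alpha}$ is a direct sum of modules $\CO_\alpha(n)$ with
\[
|n-\langle\nu,\alpha^\vee\rangle|<1 .
\]
We have $\hat w\CP(\nu)=\CP(\hat w\nu)$, and $\CP(\nu)$ is closed under direct summands by Lemma \ref{lem:line}.
For $\nu$ in an alcove $\GA$ this class depends only on $\GA$, and we denote it by $\CP(\GA)$.
It contains $\CP(\nu)$ for every $\nu$ in the closure $\overline\GA$.

\begin{lemma}\label{lem:CM}
Let $M\ne0$ be admissible, and assume that $\End(M)$ has depth three at every $\Gc_\alpha$.
Then $M\in\CP(\slope(M))$.
\end{lemma}
\begin{proof}
Using the action of $W$, it is enough to check the condition at $\Gc_\alpha$ for simple $\alpha$.
We work over $\Spec\tR_{\Gc_\alpha}$, and denote the exceptional line by $\ell$.
Since $\ell$ has codimension two, $H^1(\mathcal End\,M^\sharp)$ injects into the first cohomology on the complement of $\ell$.
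The latter is $H^2_{\Gc_\alpha}(\End(M))=0$.
By Lemma \ref{lem:line} the degrees of $M^\sharp$ on $\ell$ differ by at most one, and $M_{\Gc_\alpha}$ is the sum of the corresponding $\CO_\alpha(n)$.
The average of these degrees is $\langle\slope(M),\alpha^\vee\rangle$.
\end{proof}

\subsection{Flops}
For a root $\alpha$ and a reflexive module $M$ we set
\[
\Theta_\alpha M=S\otimes_{S^{s_\alpha}}M=\tR\otimes_{\tR^{s_\alpha}}M .
\]
This is a reflexive module, and multiplication gives an exact sequence
\begin{equation}\label{eq:Theta}
0\to s_\alpha M\to\Theta_\alpha M\to M\to0,
\end{equation}
which splits where $\alpha$ is invertible.
We have $\Theta_\alpha s_\alpha M\cong\Theta_\alpha M$ and $w\Theta_\alpha M\cong\Theta_{w\alpha}wM$.
Since $\tR$ is a Frobenius extension of $\tR^{s_\alpha}$, we also have an isomorphism of $R$-modules
\begin{equation}\label{eq:adj}
\Hom(\Theta_\alpha M,M')\cong\Hom(M,\Theta_\alpha M').
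\end{equation}

\begin{lemma}\label{lem:flop}
Let $\alpha$ be simple, and set $\CF=M^\sharp$, $\CF'=(s_\alpha M)^\sharp$.
Assume that $\CF$ is locally free.
\begin{itemize}
\item[\rm(i)]
Suppose that $\CF$ has degrees in $\{0,1\}$ on all $\alpha$-lines.
Then $\varpi_*\CF$ is locally free, and \eqref{eq:Theta} gives an exact sequence of vector bundles
\[
0\to\CF'\to\varpi^*\varpi_*\CF\to\CF\to0 .
\]
The functor $\CF\mapsto\CF'$ preserves short exact sequences of such bundles.
\item[\rm(ii)]
Suppose that $\CF$ has degrees in $\{0,1\}$ on the generic $\alpha$-line and that $\CF'$ is locally free.
Then $\CF$ has degrees in $\{0,1\}$ on all $\alpha$-lines, and $\ch(s_\alpha M)=s_\alpha\ch(M)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By Lemma \ref{lem:line}, both $R\varpi_*\CF$ and its dual $R\varpi_*\CF^\vee$ are concentrated in degree zero.
Since $Y_\alpha$ is regular, $\varpi_*\CF$ is locally free.
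The same lemma shows that $\varpi^*\varpi_*\CF\to\CF$ is surjective.
Over the regular elements of $\Gl$ this is the surjection in \eqref{eq:Theta}, so its kernel is $\CF'$.
The last assertion follows from the exactness of $\varpi^*\varpi_*$ on these bundles.

(ii) Let $p:Y'\to Y$ be the blow-up of $Y^\alpha$.
By (G3) the birational involution $s_\alpha$ is a family of Atiyah flops.
So it lifts to an involution of $Y'$, and we set $p'=p\circ s_\alpha$.
The exceptional divisor is $D=Y^\alpha\times_{C^\alpha}Y^\alpha$, with projections $p$, $p'$, and $\CO(D)$ has degree $-1$ on the fibers of both.
Comparing degrees we obtain
\[
p^*\CO(\mu)=p'^*\CO(s_\alpha\mu)(-\langle\mu,\alpha^\vee\rangle D).
\]
The bundles $p^*\CF$ and $p'^*\CF'$ agree outside $D$, and
\[
p'^*\CF'(-D)\subset p^*\CF\subset p'^*\CF'.
\]
Indeed, these inclusions may be checked at the generic point of $D$, where they follow from Lemma \ref{lem:line} (ii) and the preceding formula.
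Set
\[
\CQ=p^*\CF/p'^*\CF'(-D),\qquad\CQ'=p'^*\CF'/p^*\CF .
\]
These are $\CO_D$-modules of projective dimension at most one over $\CO_{Y'}$.
Hence they are vector bundles on $D$, and we have exact sequences
\[
0\to\CQ'(-D)\to p^*\CF|_D\to\CQ\to0,\qquad
0\to\CQ\to p'^*\CF'|_D\to\CQ'\to0 .
\]
Over the generic point of $C^\alpha$ the bundle $\CQ$ is trivial.
So it has degree zero on every fiber of $p|_D$ and of $p'|_D$.
A subbundle or a quotient bundle of degree zero of a trivial bundle on $\BP^1$ is trivial.
Therefore $\CQ$, $\CQ'(-D)$ are trivial on the fibers of $p$, and $\CQ$, $\CQ'$ are trivial on the fibers of $p'$.

Choose $\mu$ with $\langle\mu,\alpha^\vee\rangle=1$.
Then $\CQ$ and
\[
\CQ'\otimes p'^*\CO(-s_\alpha\mu)=\CQ'(-D)\otimes p^*\CO(-\mu)
\]
are trivial on the fibers of $D\to C^\alpha$, so they come from bundles $\CG_0$, $\CG_1$ on $C^\alpha$.
Restricting to the diagonal, we see that $\CF|_{Y^\alpha}$ is an extension of $\CG_0$ by $\CG_1\otimes\CO(\mu)$, and that $\CF'|_{Y^\alpha}$ is an extension of $\CG_1\otimes\CO(s_\alpha\mu)$ by $\CG_0$.
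The Chern characters of $\CG_0$, $\CG_1$ on $\CB$ are $s_\alpha$-invariant.
Both assertions follow.
\end{proof}

Twisting by a line bundle, we may replace $\{0,1\}$ by $\{n,n+1\}$ in (ii) and in the last assertion of (i).
In particular,
\begin{equation}\label{eq:ch}
\ch(\hat wM)=\hat w\ch(M)\qquad(M\in\CP(\GA),\ \hat w\in\hW).
\end{equation}

\begin{lemma}\label{lem:wall}
Let $\alpha$ be any root, $\GA$ an alcove having $\langle\nu,\alpha^\vee\rangle=0$ as a wall, and $M\in\CP(\GA)$.
Then $(\Theta_\alpha M)^\sharp$ is an extension of $M^\sharp$ and $(s_\alpha M)^\sharp$, in one of the two orders, and $\Theta_\alpha M\in\CP(\GA)$.
\end{lemma}
\begin{proof}
For the first assertion we may assume that $\alpha>0$.
Replacing $(\GA,M)$ by $(s_\alpha\GA,s_\alpha M)$ if necessary, we may also assume that $\alpha^\vee$ is positive on $\GA$.
We show by induction on the height of $\alpha$ that \eqref{eq:Theta} gives an exact sequence of vector bundles on $Y$.
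For simple $\alpha$ this is Lemma \ref{lem:flop}.

Otherwise write $\alpha=s_{\alpha_0}\alpha'$, with $\alpha_0$ simple and $\alpha'\ne\alpha_0$ positive of smaller height.
Set $M'=s_{\alpha_0}M$ and $\GA'=s_{\alpha_0}\GA$.
By induction
\[
0\to(s_{\alpha'}M')^\sharp\to(\Theta_{\alpha'}M')^\sharp\to M'^\sharp\to0
\]
is an exact sequence of vector bundles.
The alcoves $\GA'$ and $s_{\alpha'}\GA'$ are separated only by their common wall, so they lie in the same strip $n<\langle\nu,\alpha_0^\vee\rangle<n+1$.
By Lemma \ref{lem:flop} (ii) the outer terms have degrees in $\{n,n+1\}$ on all $\alpha_0$-lines, and hence so does the middle term.
Applying $s_{\alpha_0}$ and Lemma \ref{lem:flop} (i) completes the induction.

The first assertion, applied to all $(w\alpha,w\GA,wM)$, shows that $\Theta_\alpha M$ is admissible.
At $\Gc_{\alpha'}$ with $\alpha'\ne\pm\alpha$ we have $\Theta_\alpha M\cong M\oplus s_\alpha M$, and the conditions imposed by $\GA$ and $s_\alpha\GA$ coincide.
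At $\Gc_\alpha$ the module $\Theta_\alpha M$ is free, by Lemma \ref{lem:flop} (i) after conjugating $\alpha$ to a simple root.
Hence $\Theta_\alpha M\in\CP(\GA)$.
\end{proof}

\subsection{Tilting property}
\begin{lemma}\label{lem:free}
If $0\in\overline\GA$, then every $M\in\CP(\GA)$ is free over $R$.
\end{lemma}
\begin{proof}
We may assume that $\GA$ is dominant, so that Lemma \ref{lem:wall} applies to every simple root.
The bimodule $S\otimes_{S^W}S$ is a direct summand of the Bott-Samelson bimodule of a reduced expression of the longest element $w_0$ (Soergel \cite{So}).
Hence $M'=\tR\otimes_RM$ is a summand of a module obtained from $M$ by applying functors $\Theta_\alpha$ with $\alpha$ simple, and $M'\in\CP(\GA)$.

Since $M'$ is $W$-invariant, its slope is zero.
By Lemma \ref{lem:flop} (ii), $M'^\sharp$ is trivial on all $\alpha$-lines for all simple $\alpha$.
So $M'^\sharp|_\CB$ is fixed by each Demazure functor, that is, by direct and inverse image along each $\BP^1$-fibration of $\CB$.
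The composite of these functors along a reduced expression of $w_0$ is $R\Gamma(\CB,\bullet)\otimes\CO_\CB$.
Hence $M'^\sharp|_\CB$ is trivial.
By (G1) its sections extend to $Y$, so $M'$ is free over $\tR$.
As an $R$-module, $M$ is a summand of $M'$.
\end{proof}

\begin{lemma}\label{lem:small}
Let $\CF$ be a vector bundle on $Y$ such that $\Gamma(\CF)$ is free over $R$.
Then $\CF$ and $\CF^\vee$ have no higher cohomology.
\end{lemma}
\begin{proof}
By (G2) the complexes $R\Gamma(\CF)$ and $R\Gamma(\CF^\vee)$ are dual over $R$.
The resulting pairing between the reflexive modules $\Gamma(\CF)$ and $\Gamma(\CF^\vee)$ is perfect in codimension one.
So it is perfect, and $\Gamma(\CF^\vee)$ is also free.
Dualizing $\Gamma(\CF^\vee)\to R\Gamma(\CF^\vee)$ we obtain a splitting $R\Gamma(\CF)=\Gamma(\CF)\oplus C$, where $C$ has cohomology in positive degrees only.

Suppose that $C\ne0$.
Let $\Gp$ be a minimal prime of its support, $c$ the height of $\Gp$, and $f$ the dimension of the fiber over $\Gp$.
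The cohomology of $C_\Gp$ has finite length and lies in degrees $1,\dots,f$.
Hence the dual of $C_\Gp$ is non-zero and lies in degrees at least $c-f>f$.
But it is a summand of $R\Gamma(\CF^\vee)_\Gp$, which lies in degrees at most $f$.
This contradiction shows that $C=0$.
The same argument applies to $\CF^\vee$.
\end{proof}

\begin{proposition}\label{prop:tilting}
For every alcove $\GA$ there is a module $E$ such that $E^\sharp$ is a tilting generator of $D^b(\Coh Y)$ and $\CP(\GA)=\add E$.
The Chern characters of the indecomposable members of $\CP(\GA)$ are linearly independent.
\end{proposition}
\begin{proof}
Let $\CP'(\GA)$ consist of those $M\in\CP(\GA)$ for which $\Hom(M,M')$ is free over $R$ for all $M'\in\CP(\GA)$.
Let $\CT(\GA)$ be the thick subcategory of $D^b(\Coh Y)$ generated by the corresponding bundles $M^\sharp$.
We have $\hat w\CP'(\GA)=\CP'(\hat w\GA)$.
By Lemma \ref{lem:free}, $\CO(\mu)\in\CP'(\GA)$ whenever $\mu\in\Lambda\cap\overline\GA$.

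In the situation of Lemma \ref{lem:wall}, the functor $\Theta_\alpha$ preserves $\CP'(\GA)$ by \eqref{eq:adj}.
The extension in that lemma then gives $\CT(s_\alpha\GA)\subset\CT(\GA)$.
Any wall can be translated by an element of $\Lambda$ so as to pass through $0$.
Hence $\CT(\GA)$ is the same for adjacent alcoves, and therefore for all alcoves.
It follows that $\CT(\GA)$ contains all line bundles.
Since $Y$ is regular and projective over $R$, finitely many line bundles generate $D^b(\Coh Y)$.
So some $E\in\CP'(\GA)$ gives a generator $E^\sharp$.

Let $M\in\CP(\GA)$.
By Lemma \ref{lem:small} there are no higher extensions between $E^\sharp$ and $M^\sharp$ in either direction.
In particular, $E^\sharp$ is tilting.
Under the resulting derived equivalence, $M^\sharp$ corresponds to a module of finite projective dimension which has no higher extensions with the free module.
Such a module is projective, so $M\in\add E$.

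Let $E_j$ be the indecomposable summands of $E$, taken up to isomorphism.
The irreducible $\End(E)$-modules correspond to complexes $\CL_j$ supported on $\CB$, with $\chi(E_j^\sharp,\CL_{j'})=\delta_{jj'}$.
By the Riemann-Roch theorem on $\CB$, the left side is a linear function of $\ch(E_j)$.
This proves the independence.
\end{proof}

\subsection{Uniqueness}\label{ss:BM}
We recall the following from \cite{BR} and \cite[Theorem 1.5.1]{BM}.
The affine braid group acts on $D^b(\Coh\tilde\Gl)$.
Its lattice part acts by tensoring with line bundles, and over the regular elements of $\Gl$ the finite braid group acts through $W$.
There is a tilting generator $\CE$ on $\tilde\Gl$, which is a vector bundle and is equivariant for dilations.
A complex $\CL$ is called an exotic sheaf if $R\Hom(\CE,\CL)$ lies in degree zero.
The generators $T_s$ of the braid group, for $s$ an affine simple reflection, are right exact for the corresponding $t$-structure.

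Let $E_0$ be the module of sections of the pull-back of $\CE^\vee$ to $Y$.

\begin{theorem}\label{thm:unique}
The slope of $E_0$ lies in an alcove $\GA_0$, and $\CP(\GA_0)=\add E_0$.
Let $M\ne0$ be an admissible module such that $\End(M)$ is Cohen-Macaulay at every $\Gc_\alpha$.
Then $\hat wM\in\add E_0$ for every $\hat w\in\hW$ with $\hat w\slope(M)\in\overline\GA_0$.
\end{theorem}
\begin{proof}
We first show that $E_0$ is admissible (compare \cite[1.8]{BM}).
Let $w\in W$, and let $t_\mu$ be the translation by a regular dominant element $\mu$ of the root lattice.
Then $\theta=T_{t_\mu}$ acts by a line bundle, and
\[
T_w\theta=T_{wt_\mu},\qquad T_w\theta^{-1}=T_{t_\mu w^{-1}}^{-1}.
\]
(For the opposite convention on the side of the action, use the inverses of these relations.)
The skyscraper sheaf $\CO_y$ of a closed point is exotic and is fixed by $\theta$.
Since the first functor is right exact and the second is left exact, $T_w\CO_y$ is exotic.
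Thus $R\Hom(T_w^{-1}\CE,\CO_y)$ lies in degree zero for every $y$, and $T_w^{-1}\CE$ is a vector bundle.
It extends the corresponding $W$-translate of $\CE$ from the regular elements.
Passing to duals, we see that $E_0$ is admissible.

The complex $R\Gamma(\mathcal End\,E_0^\sharp)$ is self-dual over $R$ and lies in degree zero, so $\End(E_0)$ is free over $R$.
By Lemma \ref{lem:CM} we have $E_0\in\CP(\slope(E_0))$.
If $\langle\slope(E_0),\alpha^\vee\rangle$ were an integer, then $E_0^\sharp$ would be a sum of copies of one line bundle over $\Spec\tR_{\Gc_\alpha}$, and would not be a generator.
So the slope lies in an alcove $\GA_0$.
As $E_0^\sharp$ is a generator, Proposition \ref{prop:tilting} gives $\CP(\GA_0)=\add E_0$.
The last assertion now follows from Lemma \ref{lem:CM}.
\end{proof}

\section{Azumaya property}
\subsection{Local splitting}
We return to the notation of Section 1.
Let $\hO$ be the completed local ring of $Y$ at $y_0=(0,\Gb)$.
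The fiber $\Gb$ of $\tilde\Gl\to\CB$ gives a surjection $\hO\to R_\Gb$.

\begin{lemma}\label{lem:r}
There are $\hO$-algebra homomorphisms $r_\lambda:\hU\otimes_R\hO\to\Mat_d(\hO)$ $(\lambda\in X)$, restricting to $V(\lambda)$ over $R_\Gb$, such that
\[
r=(r_\lambda):\hU\otimes_R\hO\to\prod_{\lambda\in X}\Mat_d(\hO)
\]
has the following properties.
\begin{itemize}
\item[\rm(i)] The determinant of $r$ is a unit times $\prod_\lambda\Sh_\lambda^d$.
\item[\rm(ii)] After inverting $\Sh_\lambda$, the image of $r$ contains the factor with index $\lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
We first prove (i) and (ii) over $R_\Gb$ for the modules $V(\lambda)$.
Let $\epsilon_\lambda$ $(\lambda\in X)$ be the primitive idempotents of $U^0\otimes_{Z^0}S$.
The elements $f^{J_1}\epsilon_{\lambda'}e^J$ form a basis of $\hU\otimes_RR_\Gb$.
Write $|J|$ for the height of the degree of $e^J$.
Then
\[
f^{J_1}\epsilon_{\lambda'}e^J\cdot f^{J'}v_\lambda=
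\begin{cases}
0&(|J'|<|J|),\\
\delta_{\lambda\lambda'}\Sh_\lambda(J,J')f^{J_1}v_\lambda&(|J'|=|J|).
\end{cases}
\]
So the matrix of $r$ is block triangular, which gives (i).
Using only $\lambda'=\lambda$, we also see that $r_\lambda$ is surjective after inverting $\Sh_\lambda$.
Let $e^J$ be the unique monomial of maximal height.
Then $\epsilon_\lambda e^J$ kills $V(\lambda')$ for $\lambda'\ne\lambda$, and its matrix on $V(\lambda)$ has an entry dividing $\Sh_\lambda$.
The ideal generated by this element gives (ii).

Now let $a_1,\dots,a_n$ be root vectors spanning a complement of $\Gb$ in $\Gl$.
Their flows identify $\hO$ with $R_\Gb[[\tau_1,\dots,\tau_n]]$.
The product of the operators $\exp(\tau_j\partial_{a_j})$, followed by restriction to $\Gb$, is an algebra homomorphism
$\hU\to(\hU\otimes_RR_\Gb)[[\tau_1,\dots,\tau_n]]$
extending $R\to\hO$.
It induces a map
\[
\hU\otimes_R\hO\to(\hU\otimes_RR_\Gb)[[\tau_1,\dots,\tau_n]]
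\]
of free $\hO$-modules which is the identity modulo the $\tau_j$, and hence is an isomorphism.
We define $r_\lambda$ through this isomorphism.
\end{proof}

We will pass from $y_0$ to the other closed points as follows.
Each $\partial_a$ preserves the products of $\hU$ with the powers of the maximal ideal of $R$, and these have finite codimension.
So $\exp(\partial_a)$ is an automorphism of $\hU$ covering the adjoint action of $\exp a$.
Products of these automorphisms act on $\hU\otimes_R\CO_Y$, fix $S$, and move $y_0$ to any closed point of $Y$.
We refer to this as homogeneity.

\begin{lemma}\label{lem:idem}
Let $\BK$ be the field of fractions of $\tR$.
The central idempotents $1_\lambda$ $(\lambda\in X)$ given by the factors in Lemma \ref{lem:r} belong to $\hU\otimes_R\BK$.
They are fixed by the automorphisms $\exp(\partial_a)$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:r} the algebra $\hU\otimes_R\BK$ is separable.
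The normalization of $Y$ in its center splits completely over $\hO$, and by homogeneity over the completion at every closed point.
So it is a finite \'etale covering of $Y$.
Since $R$ is complete, $Y$ is proper over $R$, and $\CB$ is simply connected, this covering is trivial.
This gives the first assertion.
The group $\{\exp(c\partial_a)\mid c\in\BC\}$ is divisible, so it acts trivially on the finite set of the $1_\lambda$.
\end{proof}

Since $W$ is the Galois group of $\BK$ over the field of fractions of $R$, we obtain an action of $W$ on $X$ by
\[
1_{w\lambda}=w(1_\lambda).
\]
We denote the stabilizer of $\lambda$ by $W_\lambda$.

\subsection{Codimension one}
\begin{lemma}\label{lem:rank1}
For $\beta\in\Delta_t^+$ the reflection $s_\ub$ moves at least $(1-1/N_\beta)|X|$ elements of $X$.
\end{lemma}
\begin{proof}
Let $R_\beta$ be the quotient of $R$ corresponding to the Levi subalgebra of $\Gl$ with roots $\pm\ub$, and let $\BF$ be its field of fractions.
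Taking fixed points of the kernel of $\ub$ in $\Gt$, we see that $R_\beta$ is the completion at $t$ of $Z^0[e_\beta^{N_\beta},f_\beta^{N_\beta}]$.
The latter is the quotient of $Z$ by the homogeneous elements whose degrees are not proportional to $\beta$.

By Lemma \ref{lem:r} the discriminant of $\hU$ does not vanish identically on $\Gh$.
So $\hU$ is separable over the localization of $R$ with residue field $\BF$.
Its center there is the \'etale algebra associated with the $W$-covering $\tR$ and the $W$-set $X$.
Over $\BF$ this covering is induced from one with group $\{1,s_\ub\}$.
Set $\overline U=U\otimes_Z\overline\BF$.
It is therefore sufficient to find $(1-1/N_\beta)|X|$ irreducible $\overline U$-modules whose isomorphism classes are not fixed by the Galois group of $\BF$.
By Proposition \ref{prop:U} (iii) we may assume for this purpose that $\beta=\alpha_i$.

Let $\overline U_i\subset\overline U$ be the subalgebra generated by $U^0$, $e=e_i$, $f=f_i$.
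Grade $\overline U$ by giving $\overline U_i$ degree zero and $e_j$, $f_j$ $(j\ne i)$ degrees $1$, $-1$.
Given an irreducible $\overline U_i$-module, let the $e_j$ $(j\ne i)$ act by zero and induce to $\overline U$.
By Proposition \ref{prop:U} (i) the top degree of the induced module is the given module.
The same is then true for its unique graded irreducible quotient.
This quotient is irreducible, and its grading is unique up to shift.
We obtain a Galois equivariant injection from irreducible $\overline U_i$-modules to irreducible $\overline U$-modules.
So we may replace $\overline U$ by $\overline U_i$.

Write $q=q_{\alpha_i}$, $N=N_{\alpha_i}$, $k=k_{\alpha_i}$, $l=l_{\alpha_i}$.
The element $C=(q-1)fe+qk+l$ is central in $\overline U_i$, and
\begin{equation}\label{eq:Cas}
(q-1)^Nf^Ne^N=\prod_{j=1}^N(C-q^jk-q^{1-j}l).
\end{equation}
Since $e$ and $f$ are invertible in $\overline U_i$, each irreducible module has $N$ distinct weights $\tilde\lambda$, each of multiplicity one.
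It is determined by one of these weights and the value of $C$, which may be any solution of \eqref{eq:Cas}.
If $C=u+u'$ with $uu'=qkl$, the right side of \eqref{eq:Cas} is $u^N+u'^N-k^N-l^N$.
Fix a solution $\eta\in\overline\BF$ of
\[
\eta^2-\bigl(k^N+l^N+(q-1)^Nf^Ne^N\bigr)\eta+k^Nl^N=0 .
\]
The leading term of the discriminant of this equation is a quadratic form of rank three in the coordinates $k^N-l^N$, $e^N$, $f^N$.
Hence $\eta\notin\BF$.
The irreducible modules are thus given by the $N|X|$ pairs $(\lambda,u)$ with $u^N=\eta$, where $u'=q\tilde\lambda(kl)/u$.
Each module occurs $N$ times.
Note that $u$ and $u'$ lie in the complete local ring $R_\beta[\eta]$.

Suppose that the module is Galois fixed.
Then $u+u'$ lies in $\BF$ and is integral, so it lies in $R_\beta$.
If $u$ and $u'$ had different residues, Hensel's lemma would give $u\in R_\beta$, contrary to $\eta\notin\BF$.
Hence the residue of $u^2$ is $q\lambda(kl)$.
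By \eqref{eq:equi} this holds for at most $|X|$ pairs $(\lambda,u)$.
So at most $|X|/N$ of the $|X|$ irreducible modules are fixed.
\end{proof}

\begin{lemma}\label{lem:max}
Let $\Gp$ be a height one prime of $R$ containing $\delta^2$.
Then $\hU_\Gp$ is an Azumaya algebra over its center, and this center is integrally closed.
\end{lemma}
\begin{proof}
There is a root $\alpha=\ub$ such that the prime $(\alpha)$ of $\tR$ lies over $\Gp$.
Its inertia group is $\{1,s_\alpha\}$.
Let $R'\cong\Bbbk[[\alpha^2]]$, with $\Bbbk$ algebraically closed, be the completed strict henselization of $R_\Gp$.
Over the field of fractions of $R'$, the algebra $\hU$ is a product with one factor $\Mat_d(\Bbbk((\alpha^2)))$ for each fixed point of $s_\alpha$ in $X$ and one factor $\Mat_d(\Bbbk((\alpha)))$ for each orbit of size two.
Any maximal order in this product is isomorphic to the product of the corresponding matrix algebras over $\Bbbk[[\alpha^2]]$ and $\Bbbk[[\alpha]]$.
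Its discriminant vanishes to order $d^2n$ in $\alpha$, where $n$ is the number of elements moved by $s_\alpha$.

By Lemma \ref{lem:r} (i), \eqref{eq:ord} and \eqref{eq:equi}, the discriminant of $\hU$ vanishes to order
\[
2d\sum_{\lambda\in X}\ord_\alpha\Sh_\lambda
=2d^2\,\frac{|X|}{N_\beta}\sum_{m=1}^{N_\beta}\Bigl(1-\frac m{N_\beta}\Bigr)
=d^2\Bigl(1-\frac1{N_\beta}\Bigr)|X| .
\]
By Lemma \ref{lem:rank1} this is at most $d^2n$.
Hence $\hU\otimes_RR'$ equals any maximal order containing it.
The assertions descend from $R'$ to $R_\Gp$.
\end{proof}

\subsection{Splitting bundles}
\begin{proposition}\label{prop:Az}
Let $\lambda$ be typical.
\begin{itemize}
\item[\rm(i)]
All elements of $W\lambda$ are typical, and $\sum_{\lambda'\in W\lambda}1_{\lambda'}$ belongs to $\hU$.
The corresponding factor $\hU_\lambda$ of $\hU$ has center $\tR^{W_\lambda}$, over which it is Azumaya in codimension one.
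\item[\rm(ii)]
There is an admissible module $M_\lambda$ of rank $d$ such that $\End(M_\lambda)$ is the reflexive hull of $\hU_\lambda\otimes_{S^{W_\lambda}}S$.
The action of $\hU$ on $M_\lambda^\sharp\otimes\hO$ is given by $r_\lambda$.
We have $\hU_\lambda=\End(M_\lambda)^{W_\lambda}$.
\item[\rm(iii)]
Over the locus where $S$ is flat over $S^{W_\lambda}$, we have $\End(M_\lambda)=\hU_\lambda\otimes_{S^{W_\lambda}}S$, and this module is Cohen-Macaulay.
\end{itemize}
\end{proposition}
\begin{proof}
(i) By \eqref{eq:typ} and Lemma \ref{lem:r} (ii), $1_\lambda$ belongs to $\hU\otimes_R\hO[\delta^{-1}]$ and cuts out a matrix algebra.
By homogeneity the same holds at every closed point of $Y$.
Since $Y\to\Spec\tR$ is an isomorphism where $\delta\ne0$, flat descent shows that $1_\lambda$ belongs to $\hU\otimes_R\tR[\delta^{-1}]$ and cuts out an Azumaya algebra.
Applying $W$, we get the same for every $\lambda'\in W\lambda$.
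So $r_{\lambda'}$ is surjective after inverting $\delta$, and $V(\lambda')$ is irreducible at each point of $\Spec S[\delta^{-1}]$.
By \eqref{eq:typ}, $\lambda'$ is typical.

The sum of the $1_{\lambda'}$ is $W$-invariant, so it lies in $\hU[\delta^{-2}]$.
By Lemma \ref{lem:max} it has no poles along $\delta^2=0$, and hence lies in the free module $\hU$.
The center of $\hU_\lambda$ is a reflexive $R$-module, and multiplication by $1_\lambda$ identifies it with an order in $\BK^{W_\lambda}$.
The algebra $\hU_\lambda[\delta^{-2}]$ is separable over $R[\delta^{-2}]$, since it becomes so over $\tR[\delta^{-1}]$.
Together with Lemma \ref{lem:max}, this shows that in codimension one the center is integrally closed and $\hU_\lambda$ is Azumaya over it.
Thus the center is $\tR^{W_\lambda}=R\otimes_{S^W}S^{W_\lambda}$.

(ii) Let $\DD_\lambda$ be the reflexive hull of the sheaf of algebras $1_\lambda(\hU\otimes_R\CO_Y)$.
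By (i) the latter sheaf agrees in codimension one with $\hU_\lambda\otimes_{S^{W_\lambda}}S$ and is Azumaya there.
Its pull-back to $\hO$ is the image of $r_\lambda$.
So this image equals $\Mat_d(\hO)$ in codimension one, and $\DD_\lambda\otimes\hO=\Mat_d(\hO)$.
By homogeneity $\DD_\lambda$ is an Azumaya algebra on $Y$.

The Brauer group of $\CB$ is trivial.
The obstructions to extending a splitting bundle to the infinitesimal neighborhoods of $\CB$ lie in $H^2(\CB,\CI^n/\CI^{n+1})=0$.
By Grothendieck's existence theorem we have $\DD_\lambda=\mathcal End\,M_\lambda^\sharp$ for a vector bundle $M_\lambda^\sharp$.

The element $w\in W$ carries $\Gamma(\DD_\lambda)$ onto $\Gamma(\DD_{w\lambda})$.
Hence $wM_\lambda$ and $M_{w\lambda}$ split the same Azumaya algebra over the regular elements of $\Gl$, and
\begin{equation}\label{eq:wM}
(wM_\lambda)^\sharp\cong M_{w\lambda}^\sharp\otimes\CO(\mu)
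\end{equation}
for some $\mu\in\Lambda$.
So $M_\lambda$ is admissible.
The reflexive modules $\hU_\lambda$ and $\End(M_\lambda)^{W_\lambda}$ agree in codimension one, and hence are equal.

(iii) The algebra $\hU_\lambda$ is free over $R$.
A finite flat base change of it is Cohen-Macaulay, and in particular reflexive.
\end{proof}

The locus in (iii) contains all primes of height at most one in $S$.
It is the whole of $\Spec S$ if $W_\lambda$ is generated by reflections.

\section{Typical blocks}
\subsection{Main results}
Let $\lambda\in X$ be typical.
Define $\nu^0_\lambda\in\Lambda_\BR$ by
\[
\langle\nu^0_\lambda,\ub^\vee\rangle=-m_\beta(\lambda)/N_\beta
\qquad(\ub\text{ a simple root of }\Phi),
\]
and fix $\nu_\lambda\in\overline\GA_0\cap\hW\nu_\lambda^0$.
We denote by $\Mod_f(\hU_\lambda)$ the category of finitely generated $\hU_\lambda$-modules.

\begin{theorem}\label{thm:main}
Let $U$ be a large quantum group, $t\in K^0$, and $\lambda\in X$ a typical weight.
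\begin{itemize}
\item[\rm(i)]
The group $W$ acts on the typical weights by $s_\ub\lambda=\lambda-m_\beta(\lambda)\beta$.
The module $V_t(\lambda')$ belongs to the block $\hU_\lambda$ if and only if $\lambda'\in W\lambda$.
The center of $\hU_\lambda$ is $\tR^{W_\lambda}$.
\item[\rm(ii)]
There is a module $M\in\add E_0$, unique up to isomorphism, with
\[
\ch(M)=d\,e^{\nu_\lambda}.
\]
We have $\add M=\CP(\nu_\lambda)$, and $\hU_\lambda\cong\End(M)^{W_\lambda}$ for an action of $W_\lambda$ by $R$-algebra automorphisms.
If $W_\lambda$ is generated by reflections, then $\hU_\lambda\otimes_{S^{W_\lambda}}S\cong\End(M)$ as $R$-algebras.
\item[\rm(iii)]
If $W_\lambda=\{1\}$, then
\[
R\Gamma(Y,M^\sharp\otimes\bullet):D^b(\Coh Y)\to D^b(\Mod_f(\hU_\lambda))
\]
is an equivalence, and it identifies the exotic sheaves with the modules.
\end{itemize}
\end{theorem}

Now let $z=(t,\exp x)$ be standard, and let $\CB_x\subset\tilde\Gl$ be the fiber over $x$.
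Let $\{\CL_\sigma\}_{\sigma\in\Sigma}$ be the irreducible exotic sheaves supported on $\CB_x$.
Their classes form a basis of $K(\CB_x)$.
By \cite[Sections 5, 6]{BM} it is the specialization of Lusztig's canonical basis, with the normalization explained there.
In particular, $|\Sigma|=\dim H^*(\CB_x,\BQ)$.
Define polynomials $d_\sigma$ on $\Lambda_\BR$ and integers $r_\sigma$ by
\[
d_\sigma(\mu)=\chi(\CL_\sigma\otimes\CO(\mu))\quad(\mu\in\Lambda),\qquad
[\CO_y]=\sum_\sigma r_\sigma[\CL_\sigma]\quad(y\in\CB_x).
\]
They depend only on $\Gg^g$ and $x$.
Set $\Sigma_\lambda=\{\sigma\in\Sigma\mid d_\sigma(\nu_\lambda)\ne0\}$.

\begin{theorem}\label{thm:numerics}
Let $z$ be standard and $\lambda$ typical.
There is a direct factor $U_{z,\lambda}$ of $U_z$ to which $V_z(\lambda')$ belongs exactly when $\lambda'\in W\lambda$.
\begin{itemize}
\item[\rm(i)]
There are semisimple $U_{z,\lambda}$-modules $L_\sigma$ $(\sigma\in\Sigma_\lambda)$ with
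\[
\dim L_\sigma=d\cdot d_\sigma(\nu_\lambda),
\]
and every irreducible $U_{z,\lambda}$-module is a summand of one of them.
\item[\rm(ii)]
Assume that $W_\lambda$ is generated by reflections.
Then the $L_\sigma$ are irreducible and pairwise non-isomorphic.
If $P_\sigma$ is the projective cover of $L_\sigma$ over $U_z$, then
\[
[V_z(\lambda'):L_\sigma]=r_\sigma\quad(\lambda'\in W\lambda),\qquad
[P_\sigma:L_\tau]=|W\lambda|\,r_\sigma r_\tau .
\]
\item[\rm(iii)]
If $W_\lambda=\{1\}$, then $\Sigma_\lambda=\Sigma$, and $U_{z,\lambda}$ is Morita equivalent to the fiber of $\End(\CE^\vee)$ at $x\in\Gl$.
\end{itemize}
\end{theorem}

The proofs are given in the next two subsections.

\begin{remark}
For type $D(2,1;a)$ we have $\Gg=\mathfrak{sl}_2^{\oplus3}$ and $d=16N_1N_2N_3$, where the $N_j$ belong to the three Cartan roots.
Take $z=1$, and let $\lambda$ be typical with $W_\lambda=\{1\}$.
Theorem \ref{thm:numerics} gives eight irreducible modules, of dimensions $16n_1n_2n_3$ with $n_j\in\{m_j,N_j-m_j\}$.
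This has the form of the dimension formula for typical modules over the complex Lie superalgebra.
\end{remark}

\begin{remark}\label{rem:atypical}
Let $n_\beta$ be the order of $\beta$ in $Q/Q_0$.
The proportion of atypical weights in $X$ is at most $\sum_{\beta\notin\Delta_c^+}(N_\beta-1)/n_\beta$, and $N_\beta=2$ for an isotropic odd root.
If $\lambda$ is atypical, then $V(\lambda)$ is reducible at some points with $\delta\ne0$.
So its block is not separable over the regular semisimple elements, and Theorem \ref{thm:main} (ii) fails for it.
\end{remark}

\subsection{Proof of Theorem \ref{thm:main}}
Set $\nu=\slope(M_\lambda)$.
By Proposition \ref{prop:Az} and Lemma \ref{lem:CM} we have $M_\lambda\in\CP(\nu)$.

\begin{lemma}\label{lem:action}
We have $s_\ub\lambda=\lambda-m_\beta(\lambda)\beta$ for $\beta\in\Delta_t^+$.
\end{lemma}
\begin{proof}
Set $\alpha=\ub$ and $m=m_\beta(\lambda)$.
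Suppose first that $m=N_\beta$, so that $\lambda-m\beta=\lambda$.
By \eqref{eq:ord} and Lemma \ref{lem:r} (ii), $1_\lambda$ belongs to $\hU\otimes_R\tR_{(\alpha)}$.
It is congruent to $s_\alpha(1_\lambda)$ modulo $\alpha$.
So these two idempotents are not orthogonal, and they are equal.

Suppose next that $m<N_\beta$, and set $\lambda'=\lambda-m\beta\ne\lambda$.
We specialize to the generic point of the hyperplane $\alpha=0$ in $\Spec S$.
By Proposition \ref{prop:HY} the largest proper submodule of $V(\lambda)$ has highest degree $-m\beta$.
So there is a non-zero homomorphism $V(\lambda')\to V(\lambda)$ at this point.
By Proposition \ref{prop:Az} (i) we have $\lambda'=w\lambda$ for some $w\in W$.
The central element $f\in S^{W_\lambda}$ acts on $V(w\lambda)$ by $wf$.
Hence $wf\equiv f$ modulo $\alpha$ for all such $f$.
This forces $w\in\{1,s_\alpha\}W_\lambda$, so $\lambda'=s_\alpha\lambda$.
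\end{proof}

\begin{lemma}\label{lem:slope}
We have $\nu\in\nu_\lambda^0+\Lambda$.
\end{lemma}
\begin{proof}
Let $\alpha=\ub$ be a simple root of $\Phi$.
By Lemma \ref{lem:flop} (ii), $M_\lambda^\sharp$ has the same splitting type $\CO(n)^{d-b}\oplus\CO(n+1)^b$, $0\leqq b<d$, on all $\alpha$-lines.
Thus $\langle\nu,\alpha^\vee\rangle=n+b/d$.

The morphism $\Spec S_{(\alpha)}\to Y$, $h\mapsto(h,\Gb)$, sends the closed point to a point of an $\alpha$-line $\ell$, and the ideal of $Y^\alpha$ pulls back to $(\alpha)$.
Near $\ell$ the bundle $M_\lambda^\sharp$ is a sum of line bundles by Lemma \ref{lem:line}.
By Proposition \ref{prop:Az} (iii) and (G3), its endomorphisms there are generated by $\hU$ over the local ring of $\tR$.
By (G3) a line bundle of degree $0$ or $1$ is generated by its sections near $\ell$, while the sections of a line bundle of degree $-1$ generate its product with the ideal of $Y^\alpha$.
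Set $V=V(\lambda)\otimes_{R_\Gb}S_{(\alpha)}$.
We conclude that the image of $\hU\otimes_RS_{(\alpha)}$ in $\End(V)$ consists of all endomorphisms which preserve a certain $b$-dimensional subspace of $V/\alpha V$.

In particular, the Shapovalov matrix has corank $b$ modulo $\alpha$.
Suppose that $v\in V$ lies in its kernel modulo $\alpha^2$.
Then the coefficient of $v_\lambda$ in $uv$ is divisible by $\alpha^2$ for all $u\in\hU$, and hence for all $u\in\alpha\End(V)$.
This gives $v\in\alpha V$.
So all elementary divisors of the matrix are $1$ or $\alpha$, and $\ord_\alpha\Sh_\lambda=b$.
By \eqref{eq:ord} we obtain $b/d=1-m_\beta(\lambda)/N_\beta$.
\end{proof}

\begin{lemma}\label{lem:chern}
We have $\ch(M_\lambda)=d\,e^\nu$.
\end{lemma}
\begin{proof}
Take a regular element $a\in\Gt$, and choose $\partial_a$ to be a derivation given by the grading.
It induces a derivation of $\DD_\lambda$ over the vector field of $a$ on $Y$.
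Since $H^1(Y,\CO_Y)=0$, this comes from a lift of the vector field to $M_\lambda^\sharp$.
The zero scheme of the vector field consists of $|W|$ copies of $\Spec S$.
On each of them the lift is an endomorphism of $M_\lambda^\sharp$.

At the generic point of such a copy we have $\delta\ne0$, so the fiber of $M_\lambda^\sharp$ is irreducible under $\hU$.
By Lemma \ref{lem:r} it is the specialization of some $V(\lambda')$.
Our endomorphism is therefore the grading operator on $V(\lambda')$ plus a scalar.
The degrees occurring in $V(\lambda')$ do not depend on $\lambda'$.
Hence the traceless part of the endomorphism has the same characteristic polynomial at all the zeros in $\CB$.

Let $c_j$ be the component of $\ch(M_\lambda)e^{-\nu}$ in $H^{2j}(\CB,\BQ)$, where $j>0$.
It is the characteristic class given by the trace of the $j$-th power of the traceless part, divided by $j!$.
Let $c'$ be a product of $\dim\CB-j$ first Chern classes of line bundles.
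By Bott's residue formula \cite{Bo}, $\int_\CB c_jc'$ is a constant times the residue sum for $c'$ alone.
This sum vanishes, since the degree of $c'$ is less than $\dim\CB$.
Such products span the cohomology, so $c_j=0$.
\end{proof}

\begin{lemma}\label{lem:add}
We have $\add M_\lambda=\CP(\nu)$, and this class has at least $|W\lambda|$ indecomposable members.
\end{lemma}
\begin{proof}
By \eqref{eq:wM} every $w\in W_\lambda$ has a lift $\hat w\in\hW$ with $\hat wM_\lambda\cong M_\lambda$.
It is the unique lift fixing $\nu$.
These lifts form a group $\Gamma\cong W_\lambda$.
It permutes the set $\Xi$ of indecomposable members of $\CP(\nu)$, and preserves the subset $\Xi'$ of summands of $M_\lambda$.
By \eqref{eq:ch} and Proposition \ref{prop:tilting}, the orbit sums give linearly independent $\Gamma$-invariant classes in $H^*(\CB,\BQ)$.
Multiplication by $e^\nu$ intertwines the actions of $W_\lambda$ and $\Gamma$, and $H^*(\CB,\BQ)$ is the regular representation of $W$.
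Hence
\[
|\Xi/\Gamma|\leqq|W/W_\lambda| .
\]

The set $\Xi'$ indexes the irreducible $\End(M_\lambda)$-modules.
The group $\Gamma$ acts on it through the automorphisms of $\End(M_\lambda)$ given by $W_\lambda$.
These fix $\hU_\lambda$, so the modules in one orbit have isomorphic restrictions to $\hU_\lambda$.
For $\lambda'\in W\lambda$ the fiber of $M_{\lambda'}^\sharp$ at $y_0$ is $V_t(\lambda')$.
So the action of $\hU_\lambda$ on $V_t(\lambda')$ extends to $\End(M_{\lambda'})\cong\End(M_\lambda)$.
Choose an irreducible quotient $L$ for this larger algebra.
Then $L/\sum_if_iL$ is the one-dimensional $U^0$-module $\lambda'$, so the orbit of $L$ determines $\lambda'$.
Hence $|\Xi'/\Gamma|\geqq|W/W_\lambda|$, and $\Xi'=\Xi$.
\end{proof}

Part (i) of Theorem \ref{thm:main} follows from Proposition \ref{prop:Az} (i) and Lemma \ref{lem:action}.
Note that $\hU_\lambda$ is a block because its center is local.

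By Lemma \ref{lem:slope} there is $\hat w\in\hW$ with $\hat w\nu=\nu_\lambda$.
Set $M=\hat wM_\lambda$.
Then $\End(M)\cong\End(M_\lambda)$ as $R$-algebras, and $M\in\add E_0$ by Theorem \ref{thm:unique}.
Now (ii) follows from Proposition \ref{prop:Az}, Lemma \ref{lem:chern}, Lemma \ref{lem:add} and \eqref{eq:ch}.
The uniqueness of $M$ follows from Proposition \ref{prop:tilting}.

The same proposition shows that $\add E_0$ has at most $|W|$ indecomposable members.
If $W_\lambda=\{1\}$, then Lemma \ref{lem:add} gives $\add M=\add E_0$.
This proves (iii).
\qed

\subsection{Proof of Theorem \ref{thm:numerics}}
The algebra $\End(\CE)$ is graded by dilations, and every idempotent of its completion at $0$ is conjugate to one of degree zero.
So $M^\sharp$ is the pull-back of a bundle $\CM\in\add\CE^\vee$ on $\tilde\Gl$ which is equivariant for dilations.
Let $A_x$ be the fiber of $\End(\CM)$ at $x\in\Gl$.
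We first describe the $A_x$-modules.

Since $\CM^\vee$ is a projective exotic sheaf, the irreducible $A_x$-modules are the non-zero ones among
\[
\Hom(\CM^\vee,\CL_\sigma)=R\Gamma(\CM\otimes\CL_\sigma).
\]
We have $K(\tilde\Gl)=K(\CB)$ and $\ch(M)=d\,e^{\nu_\lambda}$, so their dimensions are $d\cdot d_\sigma(\nu_\lambda)$.
They occur with multiplicities $r_\sigma$ in the fiber of $\CM$ at any point $y\in\CB_x$.
Over the completion of $\Gl$ at $x$, the projective cover of $\CL_\sigma$ is a summand $\CE_\sigma$ of $\CE$.
Its rank is $\dim\Hom(\CE_\sigma,\CO_y)=r_\sigma$.
The module $\Hom(\CE_\tau,\CE_\sigma)$ is free over this completion, of rank $|W|r_\sigma r_\tau$.
These numbers, for $\sigma,\tau\in\Sigma_\lambda$, are therefore the Cartan invariants of $A_x$.

Let $\phi$ be the cocharacter in the definition of a standard point.
Some positive multiple $n\phi$ acts on $Z$ through automorphisms of $U$ given by the grading.
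The orbit of $z$ under it is the curve $c\mapsto(t,\exp(c^{2n}x))$.
In our slice this is the formal curve $c\mapsto c^{2n}x$, since the coordinates on $\Gz$ are $T$-invariant.
It defines a homomorphism $R\to\BF=\BC((c))$.
The grading of $U$ and the dilations give isomorphisms
\[
U_z\otimes\BF\cong\hU\otimes_R\BF,\qquad
A_x\otimes\BF\cong\End(M)\otimes_R\BF .
\]
The first one takes $V_z(\lambda')\otimes\BF$ to $V(\lambda')\otimes_{R_\Gb}\BF$.
Extension of scalars from $\BC$ to $\BF$ does not change the central idempotents, irreducible modules or multiplicities of a finite-dimensional algebra.
So we may define $U_{z,\lambda}$ by $U_{z,\lambda}\otimes\BF=\hU_\lambda\otimes_R\BF$, and work over $\BF$.

In characteristic zero, taking invariants of a finite group is exact and commutes with base change.
Hence
\[
U_{z,\lambda}\otimes\BF=(A_x\otimes\BF)^{W_\lambda}.
\]
The radical of $A_x\otimes\BF$ meets this subalgebra in a nilpotent ideal.
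The quotient by this ideal is the algebra of invariants of a semisimple algebra, which is semisimple.
So the restrictions of the irreducible $A_x\otimes\BF$-modules satisfy (i).

Assume now that $W_\lambda$ is generated by reflections.
Then
\[
A_x\otimes\BF\cong(U_{z,\lambda}\otimes\BF)\otimes_{S^{W_\lambda}}S .
\]
Since $x$ is nilpotent, the maximal ideal of $S^W$ acts by zero.
So the maximal ideals of $S^{W_\lambda}$ and $S$ generate nilpotent ideals in the two algebras, with the same quotient.
Hence the two algebras have the same irreducible modules.
Since $S$ is free of rank $|W_\lambda|$ over $S^{W_\lambda}$, the Cartan invariants of $A_x$ are $|W_\lambda|$ times those of $U_{z,\lambda}$.
This gives the formula for $[P_\sigma:L_\tau]$.

By \eqref{eq:wM}, the module $V_z(\lambda')\otimes\BF$ is the fiber of $(wM)^\sharp$ at a point over $c^{2n}x$, for some $w\in W$.
The multiplicity of $L_\sigma$ in it is the trace of a primitive idempotent.
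This trace is computed by the trace map $\End(M)\to\tR$ and the residue field of the local ring $\tR\otimes_R\BF$.
So it depends neither on $w$ nor on the point.
Taking $w=1$ we find that it equals $r_\sigma$.
This proves (ii).

Finally, let $W_\lambda=\{1\}$.
Then $U_{z,\lambda}$ and $A_x$ become isomorphic over $\BF$, and hence are isomorphic over $\BC$.
Since $\add M=\add E_0$, we obtain (iii).
\qed

\end{document}
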